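\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Nm}{N}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Adele}{\mathbf{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
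\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{The Loughran--Smeets conjecture for points of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the closed points of degree $m$ on $\PP^1$ above which a given fibration is everywhere locally soluble. We obtain an asymptotic formula with the exponent predicted by Loughran and Smeets, over any number field, as soon as each non-split fibre lies above a point of degree at most $m$. The method also settles new cases of Serre's problem and of Colliot-Th\'el\`ene's conjecture for fibrations over $\PP^n$, and it counts the fibres that are insoluble at exactly $j$ primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Closed points of the projective line}\label{sec:closed}

Fix a number field $k$. By a \emph{fibration} we mean a dominant morphism $\pi:V\to\PP^n$ from a smooth projective $k$-variety, such that the generic fibre is geometrically integral and the fibre above each point of codimension $1$ has a component of multiplicity $1$. Write $U\subset\PP^n$ for the open set above which $\pi$ is smooth, and $H$ for the naive height relative to $k$.

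Serre \cite{Ser90} asked how many members of a family of conics have a rational point. For a general fibration one counts the fibres that have points everywhere locally, and the expected answer involves the following invariant.

\begin{definition}
For a prime divisor $D\subset\PP^n$, let $\Sigma_D\subset\Gal(\overline{k(D)}/k(D))$ be the set of elements that fix some geometric component of multiplicity $1$ of the fibre above the generic point of $D$. Let $\delta_D>0$ be its Haar measure. We call $D$ \emph{bad} if $\delta_D<1$, and put $\Delta(\pi)=\sum_D(1-\delta_D)$.
\end{definition}

Extending Serre's bound, Loughran and Smeets \cite{LS16} proved that
\begin{equation}\label{eq:LS}
\#\{x\in\PP^n(k):H(x)\leq B,\ x\in\pi(V(\Adele_k))\}\ll\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}.
\end{equation}
They conjectured that this is sharp once some smooth fibre is everywhere locally soluble, and Loughran, Rome and Sofos \cite{LRS} conjectured an asymptotic formula. On $\PP^1_\QQ$, Sofos \cite{Sof16} proved sharpness for conic bundles with at most three singular fibres, and Loughran and Matthiesen \cite{LM} proved it when all non-split fibres lie above rational points. For arbitrary fibrations over $\QQ$ one has an Erd\H{o}s--Kac law, due to Loughran and Sofos \cite{LSo}, and large deviation estimates, due to Park and Sofos \cite{PS}. Neither of these produces an everywhere locally soluble fibre.

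In the qualitative theory, arbitrary fibrations over $\PP^1$ become accessible once closed points of large degree are admitted. This goes back to Salberger \cite{Sal88} and was carried out in general by Harpaz and Wittenberg \cite{HW}. We consider the quantitative question.

\medskip
Above how many closed points of degree $m$ is the fibre everywhere locally soluble?
\medskip

A closed point $P\in\PP^1$ of degree $m$ is the zero locus of an irreducible binary form of degree $m$. We let $H(P)$ be the height of that form, viewed in $\PP^m(k)$. The number of such $P$ with $H(P)\leq B$ has order $B^{m+1}$. We write $V(\Adele_k)^{\mathrm{vert}}$ for the set of adelic points orthogonal to the vertical Brauer group $\Br V\cap\pi^*\Br k(\PP^n)$. Vertical classes come from $\Br U$, so this set is non-empty whenever some fibre above $U(k)$ is everywhere locally soluble.

\begin{theorem}\label{thm:closed}
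Let $\pi:V\to\PP^1$ be a fibration over $k$, and let $m\geq1$ be such that every bad point has degree at most $m$. Then there is a constant $c\geq0$ such that
\[
\#\{P\in\PP^1:\deg P=m,\ H(P)\leq B,\ \pi^{-1}(P)(\Adele_{k(P)})\neq\emptyset\}
=(c+o(1))\frac{B^{m+1}}{(\log B)^{\Delta(\pi)}}.
\]
If $V(\Adele_k)^{\mathrm{vert}}\neq\emptyset$, then $c>0$.
\end{theorem}

The theorem applies to every fibration over $\PP^1$. The range of $m$ depends neither on the number of bad points nor on the fields that split the fibres above them. The case $m=1$ turns the lower bound of \cite{LM} into an asymptotic formula and extends it to all number fields.

\begin{example}
Let $F\in\QQ[t]$ be monic, separable and of even degree, with $r$ irreducible factors. Suppose that each factor has degree at most $m$ and remains irreducible over $\QQ(\sqrt{-1})$. Apply Theorem \ref{thm:closed} to the conic bundle $y^2+z^2=F(t)$. It shows that the number of algebraic numbers $t$ of degree $m$ and height at most $B$, for which $F(t)$ is a sum of two squares in $\QQ(t)$, is asymptotic to a positive multiple of $B^{m+1}(\log B)^{-r/2}$.
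\end{example}

\subsection{Rational points of projective space}

We obtain Theorem \ref{thm:closed} by counting rational points in a space of binary forms. The same argument handles rational points for the following class of fibrations.

\begin{definition}
A prime divisor $D\subset\PP^n$ is a \emph{norm cone} if it is given by $\Nm_{K/k}(\psi(x))=0$, where $K/k$ is a finite extension and $\psi:k^{n+1}\to K$ is a surjective $k$-linear map with non-zero kernel. Its \emph{vertex} is $\PP(\ker\psi)$. The field $k(D)$ is purely transcendental over $K$, and we say that $D$ has \emph{constant type} if $\Sigma_D$ is the preimage of a subset of $\Gal(\overline K/K)$.
\end{definition}

Thus a norm cone is a Galois orbit of at most $n$ linearly independent hyperplanes. It has constant type if, for instance, the components of the fibre above it are defined over $\overline K\cdot k(D)$.

\begin{theorem}\label{thm:cones}
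Let $\pi:V\to\PP^n$ be a fibration over $k$. Assume that each bad divisor is a norm cone of constant type, and that no vertex of a bad divisor is contained in the vertex of another. Then there is a constant $c\geq0$ such that
\[
\#\{x\in\PP^n(k):H(x)\leq B,\ x\in\pi(V(\Adele_k))\}=(c+o(1))\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}.
\]
Moreover $c>0$ if and only if $V(\Adele_k)^{\mathrm{vert}}\neq\emptyset$.
\end{theorem}

Earlier asymptotic formulae with $\Delta(\pi)>0$ typically rest on a group action, a diagonal shape or a large supply of variables; see for example \cite{Lou18,LRS,CKR,DLS} and the references in \cite{MSSW}. In Theorem \ref{thm:cones} the bad locus may have arbitrarily large degree while $n$ is fixed. The proof also gives cases of Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction.

\begin{corollary}\label{cor:BM}
In the situation of Theorem \ref{thm:cones}, assume that the fibres above the rational points of a dense open subset satisfy the Hasse principle and weak approximation. Then $V(k)$ is dense in $V(\Adele_k)^{\mathrm{vert}}$.
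\end{corollary}

For $\PP^1_\QQ$ with rational bad points, results of this kind are due to Browning, Matthiesen and Skorobogatov \cite{BMS}, and in general to Harpaz and Wittenberg \cite{HW} using work of Matthiesen \cite{Mat}. Kai \cite{Kai} obtained analogues over number fields, and Achenjang and Woo \cite{AW} allow one imaginary quadratic bad point.

\begin{example}
Let $Q_1,\dots,Q_r$ be irreducible ternary quadratic forms of rank $2$ over $k$ with distinct singular points. Let $a_i\in k^\times$ be a non-square in the splitting field of $Q_i$. Consider the intersection of quadrics
\[
y_i^2-a_iz_i^2=Q_i(x_0,x_1,x_2),\quad 1\leq i\leq r,\qquad\subset\PP^{2r+2}.
\]
Resolving the fibre product of the $r$ conic bundles gives a model $V\to\PP^2$ to which Theorem \ref{thm:cones} applies, with $\Delta(\pi)=r/2$. Hence, for every $r$, the Brauer--Manin obstruction is the only obstruction to the Hasse principle and weak approximation on $V$. If $V(k)\neq\emptyset$, then Serre's bound $B^3(\log B)^{-r/2}$ is sharp.
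\end{example}

\subsection{The number of insoluble primes}

For a closed point $P\in U$, let $\omega_\pi(P)$ be the number of finite places $v$ of $k$ such that $\pi^{-1}(P)$ has no point in some completion of $k(P)$ above $v$. For rational points this is the function studied in \cite{LSo}, where it is asked how often $\omega_\pi$ takes a given value $j$. That paper answers the question for fixed $j$ when $\Delta(\pi)=0$.

\begin{theorem}\label{thm:j}
Let $l=m$ in the situation of Theorem \ref{thm:closed}, and $l=n$ in that of Theorem \ref{thm:cones}. Fix $j\geq0$. Then there is a constant $c_j\geq0$ such that the number of points of $U$ of degree $m$, respectively degree $1$, with height at most $B$ and $\omega_\pi=j$ is
\[
(c_j+o(1))\frac{B^{l+1}(\log\log B)^j}{(\log B)^{\Delta(\pi)}}.
\]
\end{theorem}

The constants are given by \eqref{eq:cj}. When no reciprocity law intervenes they follow the Poisson pattern $c_j=c_0\Delta(\pi)^j/j!$. In general they do not, and some of them may vanish.

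We do not prove the Loughran--Smeets conjecture for rational points on an arbitrary fibration. Our method says nothing when $m$ is smaller than the degree of a bad point, and it gives no rate of convergence.

\subsection{Plan of the paper and ingredients of the proof}

Each bad divisor gives a linear map $\psi_i$ to a number field $K_i$. In Theorem \ref{thm:closed} this map evaluates a binary form at the bad point. Up to small corrections, a fibre is everywhere locally soluble when no $\psi_i(x)$ has a prime factor in a certain Chebotarev set. We must show that these events are independent, apart from local conditions and reciprocity.

In \S\ref{sec:sifted} we study one such event and construct a sieve majorant for it. This would suffice if $m+1$ were at least the sum of the degrees of the bad points. In general we follow the strategy of Green and Tao \cite{GT10}. Its number field version, as in \cite{Kai}, needs $\psi_i(\ker\psi_j)$ to span $K_i$. For us this space may be a single $k$-line, so the usual Gowers norms do not control the problem. What is needed is uniformity along prescribed directions.

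We prove this in \S\ref{sec:dual} and \S\ref{sec:corr}. The sifted set is invariant under multiplication by split prime elements, and multiplication moves the directions into general position. The concatenation theorem of Tao and Ziegler \cite{TZ} then leads back to the usual Gowers norms. Concatenation was applied to bilinear sums in number fields by Green and Sawhney \cite{GS}. The use of small prime multipliers is the method of K\'atai \cite{Kat} and Bourgain--Sarnak--Ziegler \cite{BSZ}. It was combined with nilsequences, for bounded multiplicative functions, by Frantzikinakis and Host \cite{FH} and by Sun \cite{Sun}. Our treatment of nilsequences is a qualitative form of the bilinear argument in \cite{GTmob}. Since our sets have density zero, we work relative to the majorant throughout, using the counting lemma of Conlon, Fox and Zhao \cite{CFZ}.

In \S\ref{sec:count} we deduce a counting theorem with conditions at all primes. We apply it to fibrations in \S\ref{sec:fib}.

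\begin{notation}
We write $\EE$ for an average over a finite set. A \emph{region} is a bounded Jordan measurable subset of a real vector space. The symbol $o(\cdot)$ refers to $B\to\infty$ with all other parameters fixed, whereas $o_w(1)$ tends to $0$ as $w\to\infty$. Implied constants may depend on the fields, linear maps and regions under discussion, and on the parameter $\tau$ below. Outside \S\ref{sec:dual} they do not depend on $w$, on the modulus $q$ or on a residue class, unless this is indicated.
\end{notation}

\section{Sifted sets in a number field}\label{sec:sifted}

\subsection{Set-up}

A \emph{datum} consists of a number field $K$, a finite Galois extension $K'/K$, and a conjugation-stable subset $\mathcal C\subset\Gal(K'/K)$ containing the identity. Let $d=[K:\QQ]$, let $\OO$ be the ring of integers of $K$, and let $\delta=\#\mathcal C/[K':K]$. A prime of $K$ is \emph{bad} if it is unramified in $K'$ and its Frobenius class lies outside $\mathcal C$.

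For a rational prime $p$ and $\beta\in\OO\otimes\ZZ_p$, put $\xi_p(\beta)=1$ if some bad prime above $p$ divides $\beta$, and $\xi_p(\beta)=0$ otherwise. The mean $\sigma_p$ of $\xi_p$ is at most $d/p$, and the Chebotarev density theorem gives
\begin{equation}\label{eq:cheb}
\sum_{p\leq y}\sigma_p=(1-\delta)\log\log y+\text{constant}+O(1/\log y).
\end{equation}
Let $X$ be the group of characters of $\Gal(K'/K)$ that equal $1$ on $\mathcal C$. We view them as id\`ele class characters, with local components $\chi_u$.

Fix $\tau\geq0$, put $t=\tau/\log\log B$, and let $w$ be large. The parameter $\tau$ is needed only for Theorem \ref{thm:j}. For non-zero $\beta\in\OO$ define
\[
h(\beta)=\prod_{p>w}\big(1-(1-t)\xi_p(\beta)\big),\qquad
\kappa(\beta)=1+\e^{-\tau}\sum_{1\neq\chi\in X}\ \prod_u\chi_u(\beta),
\]
where $u$ runs over the archimedean places of $K$ and those above the primes $p\leq w$. Set $h(0)=\kappa(0)=0$. By orthogonality $0\leq\kappa\leq\#X$. We normalise $h$ by putting $f=h/\fm$, where
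\begin{equation}\label{eq:mean}
\fm=\frac{\e^{\tau(1-\delta)}(d\log B)^{\delta-1}}{\Gamma(\delta)}
\prod_{p\leq w}\Big(1-\frac1p\Big)^{\delta-1}\prod_{p>w}\Big(1-\frac1p\Big)^{\delta-1}(1-\sigma_p).
\end{equation}
The last product is $1+o_w(1)$ by \eqref{eq:cheb}, so $\fm\asymp(\log w/\log B)^{1-\delta}$.

We use the fundamental lemma of the sieve \cite[Ch.~6]{FI} in the following form. Let $\alpha>0$ be small in terms of a constant $C$, and let $\mathcal P$ be a set of primes not exceeding $y\leq B^{\alpha^2}$. There are weights $|\lambda^\pm_n|\leq1$, supported on square-free $n\leq B^\alpha$ composed of primes in $\mathcal P$, such that
\begin{equation}\label{eq:sandwich}
\sum_n\lambda^-_n\prod_{p\mid n}y_p\leq\prod_{p\in\mathcal P}(1-y_p)\leq\sum_n\lambda^+_n\prod_{p\mid n}y_p
\qquad(0\leq y_p\leq1).
\end{equation}
If $y_p\leq\min(C/p,1/2)$ for all $p$, then both outer sums are $1+O(\e^{-\alpha\log B/\log y})$ times the product. (The inequalities are usually stated for $y_p\in\{0,1\}$ and extend by multilinearity.)

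In particular, suppose that $y_p:\ZZ^N\to[0,1]$ has period $p^2$ and mean $\gamma_p\ll1/p$. Then for a fixed region $\Omega$, uniformly in $M\leq B^\alpha$ and in the class $x_0$, we have
\begin{equation}\label{eq:upper}
\sum_{\substack{x\in B\Omega\\x\equiv x_0\bmod M}}\ \prod_{\substack{p>w\\p\nmid M}}(1-y_p(x))
\ll(\vol\Omega+o(1))\Big(\frac BM\Big)^N\prod_{\substack{w<p\leq B\\p\nmid M}}(1-\gamma_p).
\end{equation}

\subsection{Distribution in residue classes}

For $M\geq1$ put
\[
\rho_M(\beta)=\prod_{p\mid M,\ p>w}\frac{1-\xi_p(\beta)}{1-\sigma_p}.
\]

\begin{lemma}\label{lem:major}
Fix $M\geq1$, $b\in\OO$ and a region $\Omega\subset K\otimes\RR$. Then
\[
\sum_{\beta\in B\Omega\cap(b+M\OO)}\big(f(\beta)-\kappa(\beta)\rho_M(\beta)\big)=o(B^d).
\]
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the set of primes that divide $M$ or are at most $w$, and put
$\fm'=\fm\prod_{p\mid M,\,p>w}(1-\sigma_p)^{-1}$. Below, $\fa$ runs over the integral ideals prime to $\mathcal T$, on which $h$ is defined by the same formula as before. Let $\mathrm{Cl}$ be the quotient of the id\`ele class group by the local units outside $\mathcal T$. It is the product of the scalars $\RR_{>0}$ and a compact group. We claim that for each character $\chi$ of $\mathrm{Cl}/\RR_{>0}$ and each $y>0$,
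\begin{equation}\label{eq:weyl}
\frac{\sum_{\Nm\fa\leq yB^d}h(\fa)\chi(\fa)}{\fm'\sum_{\Nm\fa\leq yB^d}1}\longrightarrow
\begin{cases}1,&\chi=1,\\ \e^{-\tau},&1\neq\chi\in X,\\0,&\chi\notin X.\end{cases}
\end{equation}

Let $F$ be the class function on $\Gal(K'/K)$ equal to $1$ on $\mathcal C$ and to $t$ elsewhere. Apply Artin's induction theorem to $F$. This writes $\sum h(\fa)\chi(\fa)\Nm\fa^{-s}$ as a product of complex powers of Hecke $L$-functions of intermediate fields, times an Euler product converging absolutely for $\Re s>1/2$. The Hecke characters involved are trivial on $\RR_{>0}$. So the series is $\zeta(s)^z$ times a function that is holomorphic and of moderate growth in a classical zero-free region. Here $z$ is the mean of $F\chi$ if $\chi$ comes from $\Gal(K'/K)$, and $z=0$ otherwise. The Selberg--Delange method \cite[Ch.~II.5]{Ten} applies uniformly in $t$.

If $\chi\notin X$, then $\Re z$ tends to a limit smaller than $\delta$, which gives the last case. For $\chi=1$ we have $z=\delta+t(1-\delta)$, and for $1\neq\chi\in X$ we have $z=\delta-t\delta$. At $t=0$ the series is the same for all $\chi\in X$. Since $t\to0$ and $(\log B)^t=\e^\tau$, the claim follows.

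Let $J$ be the product of the groups $K_u^\times$ over the places above $\mathcal T$ and $\infty$, and let $\varphi$ be a continuous function on $J$ with compact support. The map $J\to\mathrm{Cl}$ is open with discrete kernel. Hence $\overline\varphi(c)=\sum_{y\in J,\,yc=1}\varphi(y)$ is continuous with compact support on $\mathrm{Cl}$. Let $\beta$ run over the elements of $K^\times$ that are integral outside $\mathcal T$, and let $\fa_\beta$ be the part of $(\beta)$ prime to $\mathcal T$. With $B$ acting at the archimedean places, we have
\[
\sum_\beta\varphi(\beta/B)h(\fa_\beta)=\sum_\fa h(\fa)\overline\varphi(B\fa).
\]
By \eqref{eq:weyl} and Weyl's criterion we may replace $h(\fa)/\fm'$ here by $1+\e^{-\tau}\sum_{1\neq\chi\in X}\overline\chi(\fa)$, at a cost of $o(B^d)$. If $\rho_M(\beta)\neq0$, then reciprocity shows that the value of this expression at $\fa_\beta$ is $\kappa(\beta)$. Moreover $f(\beta)=(\rho_M(\beta)+o(1))h(\fa_\beta)/\fm'$.

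This proves the lemma with continuous weights $\varphi$ supported on integral elements. By \eqref{eq:upper} we may pass to the indicator function of $\Omega$ and of the residue class.
\end{proof}

\subsection{A majorant}

Put $z=\exp(\sqrt{\log B})$. Let $\lambda_n^+$ be the weights in \eqref{eq:sandwich} for the primes in $(z,B^{\alpha^2}]$. Let $\nu$ be the multiple with mean $1$ of the non-negative periodic function
\[
\prod_{w<p\leq z}\big(1-(1-t)\xi_p(\beta)\big)\ \sum_n\lambda^+_n\prod_{p\mid n}(1-t)\xi_p(\beta).
\]
This function is at least $h$. Its mean is $O(\fm)$ and is at least $(\log B)^{-O(1)}$. Hence
\begin{equation}\label{eq:dom}
0\leq f\ll\nu.
\end{equation}

Consider a bounded number of linear maps $\ell_i:\ZZ^N\to\OO_i$, each attached to a datum. We take $\alpha$ small in terms of this bound and of the data. Call the maps \emph{independent} if for every $p>w$ each $\ell_i$ is surjective modulo $p$, and for $i\neq i'$ the function $\xi_{i,p}(\ell_i(x))\,\xi_{i',p}(\ell_{i'}(x))$ has mean $O(p^{-2})$.

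\begin{lemma}\label{lem:LFC}
Let the $\ell_i$ be independent, let $q$ have no prime factor exceeding $w$, and let $\Omega$ be a fixed convex region. Let $\mathcal K$ be the set of points of a class modulo $q$ that lie in $B\Omega$. Then
\[
\sum_{x\in\mathcal K}\prod_i\nu_i(\ell_i(x))=(1+O(1/w))\#\mathcal K+o(B^N).
\]
The implied constant depends on the $\ell_i$ only through their number, their data and the constant in the definition of independence, and it does not depend on $\Omega$. The same holds with $\rho_M$ in place of $\nu$, for any fixed $M$.
\end{lemma}

\begin{proof}
Put $y_{i,p}=(1-t)\xi_{i,p}\circ\ell_i$. By independence the mean of $\prod_i(1-y_{i,p})$ is
\begin{equation}\label{eq:localfactor}
(1+O(p^{-2}))\prod_i(1-(1-t)\sigma_{i,p}).
\end{equation}
With $t=0$, this and the Chinese remainder theorem prove the statement for $\rho_M$.

For $\nu$, expand the sums over the variables $n_i$. For each tuple $(n_i)$ apply \eqref{eq:sandwich} to the primes in $(w,z]$, with $1-y_p=\prod_i(1-y_{i,p})$. All periods that occur are $B^{O(\alpha)}$, so replacing each periodic function by its mean costs $O(B^{N-1+O(\alpha)})$ in total. The means of the functions $\prod_i\prod_{p\mid n_i}y_{i,p}$ sum to at most $(\log B)^{O(1)}$. So the relative error $O(\e^{-\alpha\sqrt{\log B}})$ from the sieve is negligible.

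These means factorise when the $n_i$ are pairwise coprime. The remaining tuples contribute at most $(\log B)^{O(1)}\sum_{p>z}p^{-2}$, both to the sum of the means and to its factorised version, and this is also negligible. After normalising, only the product of the factors $1+O(p^{-2})$ in \eqref{eq:localfactor} is left.
\end{proof}

\section{Dilates of dual functions}\label{sec:dual}

In this section all functions are bounded and real-valued. We identify $\OO$ with $\ZZ^d$ by choosing a basis.

\subsection{Dual functions}

For $v\in\OO\setminus\{0\}$ put $P(v,T)=\{nv:n\in\ZZ,\ |n|\leq T\}$. Let $P_1,\dots,P_s$ be sets of this form. A \emph{dual function along $P_1,\dots,P_s$} is a convex combination of functions
\[
G(\beta)=\EE_{u\in P_1\times\dots\times P_s}\prod_{j=1}^sg_j\big(\beta+u_j,(u_i)_{i\neq j}\big),\qquad|g_j|\leq1.
\]
This class is stable under translation and change of sign. The product of two dual functions is a dual function along the concatenation of the two lists. For finitely supported $\varphi$ define the box norm by
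\[
\|\varphi\|_{P_1,\dots,P_s}^{2^s}=\sum_\beta\ \EE_{u^0,u^1\in P_1\times\dots\times P_s}\prod_{\iota\in\{0,1\}^s}\varphi\Big(\beta+\sum_ju_j^{\iota_j}\Big).
\]
For non-zero $a\in\OO$ write $\Nm a$ for the absolute value of its norm, $a^*=(\Nm a)/a\in\OO$, and $G_a(\beta)=G(a\beta)$.

\begin{lemma}\label{lem:dual}
Let $G$ be a dual function along the sets $P_j=P(v_j,T)$.
\begin{enumerate}
\item If $\varphi$ is supported on a finite set $\mathcal K$, then
\[
\Big|\sum_\beta\varphi(\beta)G(\beta)\Big|\leq\#(\mathcal K+P_1+\dots+P_s)^{1-2^{-s}}\|\varphi\|_{P_1,\dots,P_s}.
\]
Here the lengths of the $P_j$ need not be equal.
\item The function $G_a$ is uniformly within $O(\Nm a/T)$ of a dual function along the sets $P(a^*v_j,T/\Nm a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), substitute $\beta=\beta_0-\sum u_j$. For fixed $\beta_0$ the $j$-th factor no longer depends on $u_j$. Apply the Cauchy--Schwarz inequality once for each $j$, and then H\"older's inequality in $\beta_0$.

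For (2), write $u_j=(r_j+n_j\Nm a)v_j=r_jv_j+au_j'$, where $0\leq r_j<\Nm a$ and $u'_j=n_ja^*v_j$. Up to the stated error we may let $|n_j|\leq T/\Nm a$ independently of $r_j$. For fixed $(r_j)$ the $j$-th factor depends only on $\beta+u'_j$ and on the other $u'_i$.
\end{proof}

For the rest of the section $B$ runs through a sequence tending to infinity, and limits and asymptotic notation are taken along a non-principal ultrafilter. A function $G$ depending on $B$ is \emph{aperiodic} if its sum over $B\Omega\cap(b+M\OO)$ is $o(B^d)$ for every fixed cube $\Omega$ and every fixed class $b$ modulo $M$.

Suppose that for each large power of two $A$ we are given a set $\Pi_A\subset\OO$, with the following properties:
\begin{equation}\label{eq:blocks}
\begin{gathered}
\text{all conjugates of each $a\in\Pi_A$ have modulus $\asymp A$, and $\#\Pi_A\gg A^d/\log A$;}\\
\text{the sets are disjoint and the norms of all their elements are pairwise coprime.}
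\end{gathered}
\end{equation}
Put $L_A=\sum_{a\in\Pi_A}1/\Nm a\asymp A^{-d}\#\Pi_A$, so that $\sum_AL_A$ diverges. Write
\[
\langle F,F'\rangle_A=\lim\,(A/B)^d\sum_\beta F(\beta)F'(\beta),\qquad\|F\|_A^2=\langle F,F\rangle_A.
\]

\begin{proposition}\label{prop:key}
Fix non-zero $v_1,\dots,v_s\in\OO$ and $\vartheta>0$. Let $G$ be an aperiodic dual function along the sets $P(v_j,\vartheta B)$, supported where $|\beta|\ll B$. For every $\varepsilon>0$ there is a finite set $\mathcal A$ of powers of two with $L=\sum_{A\in\mathcal A}L_A\geq1/\varepsilon$ and
\[
\sum_{A\in\mathcal A}\frac{L_A}L\,\big\|\EE_{a\in\Pi_A}G_a\big\|_A^2\leq\varepsilon.
\]
\end{proposition}

\subsection{A decomposition}

A \emph{nilsequence} is a function $\beta\mapsto\Phi(\bg(\beta)\Lambda)$. Here the filtered nilmanifold $Y=\mathsf N/\Lambda$, with $\mathsf N$ connected and simply connected, and the Lipschitz function $\Phi$ are fixed. The polynomial sequence $\bg:\ZZ^d\to\mathsf N$ may depend on $B$.

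For $j\geq1$ let $\mathfrak M_j$ be the set of real sequences, indexed by $B$, of the form $n_B/M+O(B^{-j})$ with $n_B\in\ZZ$ and $M$ fixed. It is a $\QQ$-subspace of the ultrapower of $\RR$. A real polynomial of bounded degree depending on $B$ is \emph{major} if, for each $j\geq1$, its coefficients of degree $j$ lie in $\mathfrak M_j$. This property is unaffected, in both directions, by a substitution $n\mapsto n_0+Mn$ with $M\geq1$ fixed and $n_0=O(B)$ integral. Call $\bg$ \emph{irrational} if $\eta\circ\bg$ is not major for any non-trivial horizontal character $\eta:\mathsf N\to\RR$.

We need two results of Green and Tao \cite[Thms.~8.6 and 10.2]{GT12}. We use them only on cubes, where the restriction in the erratum plays no role. For their ultralimit form see \cite[App.~D]{GTZ}.

\begin{itemize}
\item[(E)] Given $Y$, a Lipschitz function $\Phi$ of mean zero and $\gamma>0$, there is a finite set $\mathcal E$ of non-trivial horizontal characters with the following property. Suppose that the average of $\Phi(\bg(n)\Lambda)$ over a cube of side $\asymp B$, at distance $O(B)$ from the origin, has modulus at least $\gamma$. Then $\eta\circ\bg$ is major for some $\eta\in\mathcal E$. The set $\mathcal E$ depends on neither $\bg$ nor the cube.
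\item[(F)] On such a cube every $\bg$ factors as $\bg_1\bg_2\bg_3$. Here $\bg_1$ is bounded and $O(1/B)$-Lipschitz, $\bg_2$ is an irrational sequence in a fixed rational subgroup, and $\bg_3\Lambda$ has a fixed period and takes values in a fixed finite set of rational points.
\end{itemize}

Let $\mathcal B$ be a cube of side $\asymp B$ containing the support of $G$. A \emph{partition into cells} cuts $\mathcal B$ into a fixed number of equal cubes, and cuts these into classes to a fixed modulus.

\begin{lemma}\label{lem:decomp}
Let $|G|\leq1$ be aperiodic and let $\varepsilon>0$. Then $G=G^{\mathrm{irr}}+G^{\mathrm{sml}}+G^{\mathrm{unf}}$, where the three functions are supported on $\mathcal B$, are bounded by an absolute constant, and satisfy the following.
\begin{enumerate}
\item There is a partition into cells on each of which $G^{\mathrm{irr}}$ is a nilsequence with $\bg$ irrational and $\Phi$ of mean zero.
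\item $\lim\EE_{\beta\in\mathcal B}G^{\mathrm{sml}}(\beta)^2\ll\varepsilon^2$.
\item Every normalised Gowers norm of $G^{\mathrm{unf}}$ on $\mathcal B$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
On the Loeb space of $\mathcal B$, take the conditional expectation of $G$ with respect to the $\sigma$-algebra generated by all nilsequences. Let $G^{\mathrm{unf}}$ be a bounded internal lift of the difference between $G$ and this expectation. It is orthogonal to every nilsequence, so (3) follows from the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. (That theorem extends to $\ZZ^d$, since a linear Freiman isomorphism maps $\mathcal B$ into an interval of length $O(B^d)$.) Nilsequences form an algebra that is stable under composition with Lipschitz maps. So the conditional expectation is within $\varepsilon$ in $L^2$ of a nilsequence bounded by $1$.

Apply (F) to this nilsequence. Choose cells on which $\bg_3\Lambda$ is constant and $\bg_1$ is nearly constant. On each cell the nilsequence is then within $\varepsilon$ of one of the form $\Phi'(\bg_2(\beta)\Lambda')$. Here $\Lambda'$ is a lattice in the rational subgroup, commensurable with the original one, so $\bg_2$ is still irrational. Define $G^{\mathrm{irr}}$ on the cell by subtracting from $\Phi'$ its mean.

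The functions $G$, $G^{\mathrm{unf}}$ and $G^{\mathrm{irr}}$ all have average $o(1)$ on each cell, by aperiodicity, by (3) and by (E) respectively. Hence the means that we subtracted agree, up to sign and $O(\varepsilon)$, with the averages of the $L^2$ error over the cells. They therefore form a function of $L^2$ norm $O(\varepsilon)$. This proves (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Decompose $G$ as in Lemma \ref{lem:decomp}. In the next two lemmas and the conclusion of the proof, $a$ and $a'$ run over $\Pi_A$.

\begin{lemma}\label{lem:unf}
For all large $A$ and all $a$ we have $\EE_{a'}|\langle G_a^{\mathrm{unf}},G_{a'}\rangle_A|\ll\varepsilon$.
\end{lemma}

\begin{proof}
Put $\varphi=G_a^{\mathrm{unf}}$. The indicator function of $a\OO$ is an average of additive characters, so all Gowers norms of $\varphi$ tend to zero.

Let $Q_{a',j}=P(a'^*v_j,\vartheta B/\Nm a')$. By \eqref{eq:blocks}, these sets and the support of $\varphi$ lie in a ball of radius $O(B/A)$. We may therefore work in $\OO/M\OO$, where $M$ is about a large constant times $B/A$, with norms normalised by the uniform probability measure. Lemma \ref{lem:dual} gives
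\[
|\langle\varphi,G_{a'}\rangle_A|\ll\lim\|\varphi\|_{Q_{a',1},\dots,Q_{a',s}},
\]
with a constant independent of $A$.

The Bessel inequality for box norms of Tao and Ziegler \cite[\S1.5]{TZ} states the following. Let $\varphi$ be bounded and let $Q_{i,1},\dots,Q_{i,s}$ be symmetric progressions of bounded rank, indexed by $i$ in a finite set. If $\EE_i\|\varphi\|_{Q_{i,1},\dots,Q_{i,s}}\geq\varepsilon$, then
\[
\EE_{i,i'}\|\varphi\|_{(\gamma Q_{i,j}+\gamma Q_{i',j'})_{1\leq j,j'\leq s}}\geq\gamma,
\]
where $\gamma>0$ depends only on $\varepsilon$, $s$ and the bounds. Here $\gamma Q$ is $Q$ with its lengths multiplied by $\gamma$, and sums are taken as multisets.

Suppose that $\EE_{a'}\|\varphi\|_{Q_{a',1},\dots,Q_{a',s}}\geq\varepsilon$, and fix a power of two $J\geq d$. Iterating the inequality gives $\gamma_1,\gamma_2>0$, independent of $A$ and $B$, such that
\begin{equation}\label{eq:bessel}
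\EE_{a_1,\dots,a_J\in\Pi_A}\|\varphi\|_{(\gamma_1Q_{a_1,j_1}+\dots+\gamma_1Q_{a_J,j_J})_{1\leq j_1,\dots,j_J\leq s}}\geq\gamma_2.
\end{equation}
Call a tuple \emph{generic} if $v_{j_1}/a_1,\dots,v_{j_d}/a_d$ is a $\QQ$-basis of $K$ for all $j_1,\dots,j_d$. Each of the relevant determinants is a non-zero rational function of the coordinates of the tuple. So there are $O(A^{dJ-1})$ non-generic tuples, and their proportion tends to zero as $A\to\infty$.

For a generic tuple, each of the $\ell=s^J$ multisets in \eqref{eq:bessel} defines a probability measure of density $O_{A,\gamma_1}(1)$ with respect to the uniform one. Write $\partial_u\varphi(\beta)=\varphi(\beta)\varphi(\beta+u)$. The $2^\ell$-th power of the box norm is then
\[
\ll_{A,\gamma_1}\EE_{u_1,\dots,u_\ell}\big|\EE_\beta\,\partial_{u_1}\cdots\partial_{u_\ell}\varphi(\beta)\big|\leq\|\varphi\|_{U^{\ell+1}}^{2^\ell},
\]
which tends to zero with $B$. This contradicts \eqref{eq:bessel} once $A$ is large.
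\end{proof}

\begin{lemma}\label{lem:irr}
For all large $A$ we have $\|\EE_aG^{\mathrm{irr}}_a\|_A^2\ll\varepsilon$.
\end{lemma}

\begin{proof}
It is enough to show that $|\langle G_a^{\mathrm{irr}},G^{\mathrm{irr}}_{a'}\rangle_A|>\varepsilon$ for only $O(A^{2d-1})$ pairs $(a,a')$, where the constant may depend on the decomposition. Let $M$ be the modulus of the cells.

Fix the cells that contain $a\beta$ and $a'\beta$. This restricts $\beta$ to a union of classes modulo $M$ in a convex set of diameter $O(B/A)$. Tile that set by cubes whose side is a small multiple of $B/A$. For a pair as above we find two cells, a cube and a class modulo $M$ on which
\[
\Phi(\bg(a\beta)\Lambda)\,\Phi'(\bg'(a'\beta)\Lambda')
\]
has average of modulus at least $\gamma$. Here the two nilsequences are those of the two cells, and $\gamma>0$ is independent of $A$, $a$ and $a'$. Apply (E) on the product nilmanifold. We obtain horizontal characters $(\eta,\eta')\neq(0,0)$, from a finite set independent of $A$, $a$ and $a'$, such that
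\[
\eta(\bg(a\beta))+\eta'(\bg'(a'\beta))
\]
is a major polynomial in $\beta$.

Suppose that $\eta\neq0$; the other case is symmetric. Let $R_j$ and $R'_j$ be the homogeneous parts of degree $j$ of $\eta\circ\bg$ and $\eta'\circ\bg'$. As $\bg$ is irrational, some $R_j$ with $j\geq1$ has a coefficient outside $\mathfrak M_j$. Choose a $\QQ$-linear functional $\lambda$ that vanishes on $\mathfrak M_j$ but not on this coefficient. It can be chosen in terms of the cell and $\eta$ alone. Applying $\lambda$ to coefficients and setting $\beta=1$ gives
\[
(\lambda R_j)(a)+(\lambda R'_j)(a')=0.
\]
So $(a,a')$ is a zero of one of finitely many non-zero polynomials in $2d$ variables. Each has $O(A^{2d-1})$ integer zeros of size $O(A)$.
\end{proof}

We now finish the proof of Proposition \ref{prop:key}. Expand one of the two factors in $\|\EE_aG_a\|_A^2$ using the decomposition. As $\|G_a\|_A\ll1$, the two lemmas give
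\[
\|\EE_aG_a\|_A^2\ll\varepsilon^{1/2}+\big(\EE_a\|G^{\mathrm{sml}}_a\|_A^2\big)^{1/2}
\]
for all large $A$. Choose a finite set $\mathcal A$ of such $A$ with $L\geq\varepsilon^{-4}$. Let $n(\beta)$ be the number of elements of $\bigcup_{A\in\mathcal A}\Pi_A$ that divide $\beta$. By coprimality $\lim\EE_{\beta\in\mathcal B}(n(\beta)-L)^2\leq L$. Hence
\[
\sum_{A\in\mathcal A}\frac{L_A}L\,\EE_a\|G_a^{\mathrm{sml}}\|_A^2\ll\lim\EE_{\beta\in\mathcal B}\frac{n(\beta)}LG^{\mathrm{sml}}(\beta)^2\ll\varepsilon^2+L^{-1/2}\ll\varepsilon^2.
\]
The sum in the proposition is therefore $O(\varepsilon^{1/2})$, with a constant independent of $\varepsilon$. Since $\varepsilon$ is arbitrary, this suffices. \qed

\section{Correlations of sifted sets}\label{sec:corr}

\subsection{Uniformity along fixed directions}

Call a class $b$ modulo $q$ \emph{admissible} if $q$ has no prime factor exceeding $w$ and if, for each $\chi\in X$ and each place $u$ above a prime $p\leq w$, the function $\chi_u$ is constant on the non-zero elements of $b+q\OO$. On such a class $\kappa(\beta)$ depends only on the signs of $\beta$ at the real places.

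\begin{proposition}\label{prop:uniform}
Fix non-zero $v_1,\dots,v_s\in\OO$, a number $\vartheta>0$, and a compact convex set $R\subset K\otimes\RR$ on which the norm does not vanish. Let $b$ modulo $q$ be admissible, and let $\kappa_0$ be the value of $\kappa$ on $\mathcal K=BR\cap(b+q\OO)$. Let $G$ be a dual function along the sets $P(qv_j,\vartheta B/q)$ that is supported on $\mathcal K$. Then
\[
\limsup_{B\to\infty}\Big(\frac qB\Big)^d\Big|\sum_\beta(f(\beta)-\kappa_0)G(\beta)\Big|=o_w(1),
\]
uniformly in $b$, $q$ and $G$.
\end{proposition}

\begin{proof}
We may assume that $w$ exceeds every prime dividing some $\Nm v_j$.

We first remove the periodic part of $G$. For a large multiple $M$ of $q$, let $\mathcal U$ be the set of points of $M\OO$ in $[0,B/M)^d$, and put $G^\flat(\beta)=\EE_{u\in\mathcal U}G(\beta-u)$. For fixed $M$, Lemma \ref{lem:major} gives
\[
\EE_{u\in\mathcal U}f(\beta+u)=\kappa_0\rho_M(\beta)+o(1).
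\]
This is uniform in $\beta\in\mathcal K$, because $f\geq0$ allows comparison with finitely many cubes. Thus $\sum fG^\flat=\kappa_0\sum\rho_MG+o(B^d)$.

Apply Lemma \ref{lem:dual}(1) to $(\rho_M-1)\mathbf 1_{\mathcal K}$. The box norm involves the maps $\beta+\sum_jn_j^{\iota_j}v_j$, where $(\beta,n^0,n^1)$ runs over a class modulo $q$ in a convex set. These maps are independent. Indeed each is surjective in $\beta$, and of any two, one involves a variable that is absent from the other and whose coefficient is a unit at all $p>w$. Expanding the product and using Lemma \ref{lem:LFC}, we get
\begin{equation}\label{eq:flat}
\sum fG^\flat=\kappa_0\sum G+O\big(w^{-2^{-s}}(B/q)^d\big)+o(B^d).
\end{equation}
By a diagonal argument, \eqref{eq:flat} remains true if $M$ tends to infinity sufficiently slowly with $B$, in such a way that it is eventually divisible by every integer.

With this choice $G^\sharp=(G-G^\flat)/2$ is aperiodic, since the indicator function of a fixed class in a cube is almost invariant under translation by $\mathcal U$. It is also a dual function along the same sets as $G$. Its support lies in a set $\mathcal K'=\{\beta\in b+q\OO:|\beta|\leq CB\}$ with $C\ll1$. It remains to bound $\sum fG^\sharp$. We pass to a sequence of $B$ that attains the upper limit, and take limits along an ultrafilter.

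Consider the primes $p>w$ that split completely in the normal closure over $\QQ$ of the compositum of $K'$ and the Hilbert class field of $K$. For these primes $\xi_p=0$. For each of them choose $a\in\OO$ with $\Nm a=p$ and with all conjugates of modulus $\asymp p^{1/d}$. This is possible by Dirichlet's unit theorem, with constants depending only on $K$. Among the $a$ with $A^d<p\leq(2A)^d$, let $\Pi_A$ consist of those in the most popular class modulo $q$. Then \eqref{eq:blocks} holds, and only the constant in the lower bound for $\#\Pi_A$ depends on $q$. Moreover $f(a\beta)=f(\beta)$ for all these $a$.

Let $\mathcal A$ and $L$ be given by Proposition \ref{prop:key} for $G^\sharp$ and $\varepsilon$, and define $n(\beta)$ as in its proof. Apply Lemma \ref{lem:major} to the modulus $q\prod_a\Nm a$, for which $\rho=1$. It gives $\sum_{\mathcal K'}f\cdot(n-L)^2\ll L(B/q)^d$ and $\sum_{\mathcal K'}f\ll(B/q)^d$. By the Cauchy--Schwarz inequality,
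\begin{equation}\label{eq:TK}
\sum fG^\sharp=\sum_{A\in\mathcal A}\frac{\#\Pi_A}L\sum_\beta f(\beta)F_A(\beta)+O\big(\varepsilon^{1/2}(B/q)^d\big),
\qquad F_A=\EE_{a\in\Pi_A}G_a^\sharp.
\end{equation}
The elements of $\Pi_A$ lie in one invertible class modulo $q$. So the functions $G^\sharp_a$ are all supported on the intersection $\mathcal K_A$ of one class modulo $q$ with a ball of radius $O(B/A)$. By \eqref{eq:dom}, Lemma \ref{lem:LFC} and the Cauchy--Schwarz inequality, the term of \eqref{eq:TK} indexed by $A$ is
\begin{equation}\label{eq:CS}
\ll\frac{L_A}L\Big(\frac Bq\Big)^d\Big(\Big(\frac{qA}B\Big)^d\sum_\beta\nu(\beta)F_A(\beta)^2\Big)^{1/2}.
\end{equation}

By Lemma \ref{lem:dual}(2), each product $G^\sharp_aG^\sharp_{a'}$ is within $o(1)$ of a dual function along $2s$ progressions. Their steps are $qa^*v_j$ and $qa'^*v_j$, and their diameters are $O(B/A)$. Apply Lemma \ref{lem:dual}(1) to $(\nu-1)\mathbf 1_{\mathcal K_A}$. The maps in the box norm are again independent, with a constant that does not depend on $a$ or $a'$. This is because $a^*$ and $a'^*$ are units at every $p$ with $\xi_p\neq0$. Lemma \ref{lem:LFC} therefore gives
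\[
\sum_\beta(\nu(\beta)-1)F_A(\beta)^2\ll w^{-2^{-2s}}(B/qA)^d.
\]
Insert this in \eqref{eq:CS}, sum over $A$ and use Proposition \ref{prop:key}. We obtain
\[
\lim\Big(\frac qB\Big)^d\Big|\sum fG^\sharp\Big|\ll\big(w^{-2^{-2s}}+q^d\varepsilon\big)^{1/2}+\varepsilon^{1/2}.
\]
Letting $\varepsilon\to0$ and recalling \eqref{eq:flat} completes the proof.
\end{proof}

\subsection{The correlation estimate}\label{sec:system}

Fix $r\geq3$ data, distinguished by subscripts, and linear maps $\psi_i:\ZZ^N\to\OO_i$ with finite cokernel. Assume that
\begin{equation}\label{eq:kernels}
\ker\psi_j\not\subset\ker\psi_i\qquad\text{for all }i\neq j.
\end{equation}
Put $\mathcal N(x)=\prod_i\Nm_{K_i/\QQ}\psi_i(x)$. The linear factors of $\mathcal N$ over $\overline\QQ$ are pairwise non-proportional. Indeed, those belonging to a single $i$ are linearly independent, and each of them has $\ker\psi_i$ as its set of integer zeros. Call a class $x_0$ modulo $q$ in $\ZZ^N$ admissible if all the classes $\psi_i(x_0)$ are.

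\begin{theorem}\label{thm:corr}
Let $R\subset\RR^N$ be a closed cube on which $\mathcal N$ does not vanish. Let $\mathcal K$ be the set of points of an admissible class in $BR$, and let $\kappa_i$ denote the constant value of $\kappa_i\circ\psi_i$ on $\mathcal K$. Then, uniformly in the class and its modulus,
\[
\limsup_{B\to\infty}\Big|\EE_{x\in\mathcal K}\prod_if_i(\psi_i(x))-\prod_i\kappa_i\Big|=o_w(1).
\]
\end{theorem}

We first recall the relative counting lemma of \cite{CFZ}. Let $I$ be a finite set, and consider functions on $I^r$ such that a function with subscript $i$ does not depend on the $i$-th variable. The \emph{cut norm} of $F_i$ is the supremum of $|\EE\, F_i\prod_{j\neq i}g_j|$ over all $|g_j|\leq1$ that depend on neither the $i$-th nor the $j$-th variable.

\begin{lemma}[Conlon--Fox--Zhao]\label{lem:CFZ}
For every $\gamma>0$ there is an $\varepsilon>0$, depending only on $\gamma$ and $r$, with the following property. Let $0\leq F_i\leq\nu_i$ and $0\leq F_i'\leq1$, and suppose that each $F_i-F'_i$ has cut norm at most $\varepsilon$. Suppose that every subproduct of
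\[
\prod_{i=1}^r\ \prod_{\iota\in\{0,1\}^{\{1,\dots,r\}\setminus\{i\}}}\nu_i\big((n_j^{\iota_j})_{j\neq i}\big)
\]
has average within $\varepsilon$ of $1$ as $n^0,n^1$ run over $I^r$. Then $|\EE\prod F_i-\EE\prod F_i'|\leq\gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
By \eqref{eq:kernels} there are $y_j\in\ker\psi_j$ with $\psi_i(y_j)\neq0$ for all $i\neq j$. Let $\vartheta>0$ be small and let $I=\{n\in q\ZZ:|n|\leq\vartheta B\}$. For $x\in\mathcal K$ and $n\in I^r$ put
\[
f_{i,x}(n)=f_i\Big(\psi_i\Big(x+\sum_jn_jy_j\Big)\Big),
\]
and define $\nu_{i,x}$ in the same way. These functions do not depend on $n_i$. Applying \eqref{eq:dom} and Lemma \ref{lem:LFC} near the faces of $BR$ shows that the average in the theorem is $\EE_x\EE_n\prod_if_{i,x}(n)+O(\vartheta)$.

Let $S(x)$ be one of the averages in Lemma \ref{lem:CFZ}, formed with the $\nu_{i,x}$. The maps that occur in $\EE_xS(x)$ and $\EE_xS(x)^2$ are independent. For two maps with different $i$, this follows from the non-proportionality of the factors of $\mathcal N$. For two maps with the same $i$, one involves a variable that is absent from the other. So $\EE_x(S(x)-1)^2\ll1/w$ by Lemma \ref{lem:LFC}.

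The cut norm of $f_{i,x}-\kappa_i$ depends only on $\beta_0=\psi_i(x)$, and each $\beta_0$ arises from $O((B/q)^{N-d_i})$ points of $\mathcal K$. For each $\beta_0\in\psi_i(\mathcal K)$ choose functions $g_{j,\beta_0}$ that attain the cut norm with positive sign, and put $g_{j,\beta_0}=0$ for all other $\beta_0$. The sum of the cut norms over $\beta_0$ is $\sum_\beta(f_i(\beta)-\kappa_i)G(\beta)$, where
\[
G(\beta)=\EE_n\prod_{j\neq i}g_{j,\beta_0}(n),\qquad\beta_0=\beta-\sum_{j\neq i}n_j\psi_i(y_j).
\]
This is a dual function along the sets $P(q\psi_i(y_j),\vartheta B/q)$ with $j\neq i$. For small $\vartheta$ its support is as required in Proposition \ref{prop:uniform}. Hence the average over $x$ of the cut norm is $o_w(1)$.

Divide the $f_{i,x}$ and the $\kappa_i$ by a suitable constant and apply Lemma \ref{lem:CFZ}. It gives $\EE_n\prod_if_{i,x}=\prod_i\kappa_i+o_w(1)$ for all $x$ outside a set of proportion $o_w(1)$. That set contributes $o_w(1)$, by the Cauchy--Schwarz inequality and the bound $\EE_xS(x)^2\ll1$. Finally we let $w\to\infty$ and then $\vartheta\to0$.
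\end{proof}

\section{Counting with conditions at all primes}\label{sec:count}

\subsection{Set-up}

We keep the data and the maps of \S\ref{sec:system}, and put $\Delta=\sum_i(1-\delta_i)$. Let $Z$ be a closed subscheme of $\mathbb A^N_\ZZ$ whose generic fibre has codimension at least $2$. Call $x\in\ZZ_p^N$ \emph{ordinary} if $x\bmod p\notin Z$ and $p^2\nmid\mathcal N(x)$. Suppose that we are given functions $\theta_p:\ZZ_p^N\to\ZZ_{\geq0}\cup\{\infty\}$ such that each set $E_p=\{\theta_p=0\}$ has boundary of measure zero, and such that
\begin{equation}\label{eq:hyp}
\theta_p(x)=\sum_i\xi_{i,p}(\psi_i(x))\qquad\text{for all large $p$ and all ordinary $x$.}
\end{equation}
We may enlarge $Z$ so that it contains the locus where two of the norms vanish. Put $\omega(x)=\sum_p\theta_p(x)$.

From now on $X=\prod_iX_i$. For $\chi=(\chi_i)\in X$ let $|\chi|$ be the number of $i$ with $\chi_i\neq1$. For a place $v$ of $\QQ$ put $\chi_v(x)=\prod_i\prod_{u\mid v}\chi_{i,u}(\psi_i(x))$. Given a region $\Omega\subset\RR^N$, define
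\[
c(\chi)=\prod_i\frac{d_i^{\delta_i-1}}{\Gamma(\delta_i)}\cdot\int_\Omega\chi_\infty(x)\,\mathrm dx\cdot\prod_p\Big(1-\frac1p\Big)^{-\Delta}\int_{E_p}\chi_p(x)\,\mathrm dx.
\]
The non-ordinary vectors have measure $O(p^{-2})$. For large $p$ the set $E_p^\circ$ of ordinary vectors in $E_p$ has measure $1-\sum_i\sigma_{i,p}+O(p^{-2})$, and $\chi_p=1$ on it. So the product converges, by \eqref{eq:cheb}.

\begin{theorem}\label{thm:abstract}
For each $j\geq0$ we have
\[
\#\{x\in B\Omega\cap\ZZ^N:\omega(x)=j\}=(c_j+o(1))\frac{B^N(\log\log B)^j}{(\log B)^\Delta},
\]
where
\begin{equation}\label{eq:cj}
c_j=\frac1{j!}\sum_{\chi\in X}c(\chi)(\Delta-|\chi|)^j.
\end{equation}
Moreover $c_0>0$ provided that, for all large $w$, the set
\begin{equation}\label{eq:positive}
\Big\{(x_v)\in\Omega\times\prod_{p\leq w}E_p:\chi_\infty(x_\infty)\prod_{p\leq w}\chi_p(x_p)=1\text{ for all }\chi\in X\Big\}
\end{equation}
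has positive measure.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:abstract}}

Recall that $t=\tau/\log\log B$. With the conventions $0^0=1$ and $t^\infty=0$, put
\[
S=\sum_{x\in B\Omega}t^{\omega(x)},\qquad
S_w=\sum_{\substack{x\in B\Omega\\x\in E_p\text{ for }p\leq w}}\ \prod_ih_i(\psi_i(x)).
\]

\begin{lemma}\label{lem:tail}
We have $S-S_w\ll(1/w+o(1))B^N(\log B)^{-\Delta}$.
\end{lemma}

\begin{proof}
We may ignore the $O(B^{N-1})$ zeros of $\mathcal N$. Let $W(x)$ be $t$ raised to the number of primes $p>w$ at which $x$ is ordinary and $\theta_p(x)=1$. Both summands are at most $W(x)$. The bound \eqref{eq:upper} applies to $W$, with $\gamma_p=(1-t)\sum_i\sigma_{i,p}+O(p^{-2})$. For the moduli used below, the product in \eqref{eq:upper} is $O((\log w/\log B)^\Delta)$.

If $x\notin E_p$ for some $p\leq w$, then $t^{\omega(x)}\leq tW(x)$. As $t\to0$, these $x$ are negligible. For the other $x$ the two summands agree by \eqref{eq:hyp}, unless $x$ is non-ordinary at some $p>w$.

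Put $y=(\log B)^{r+1}$, and suppose first that $p\leq y$. Cover $\prod_{p'\leq w}E_{p'}$ by classes of total density $O((\log w)^{-\Delta})$, to a modulus composed of primes up to $w$. The non-ordinary vectors fill classes modulo $p^2$ of density $O(p^{-2})$. By \eqref{eq:upper} the total contribution is $O(w^{-1}B^N(\log B)^{-\Delta})$.

For $p>y$ we use only $W\leq1$. The number of $x$ that lie on $Z$ modulo some $p>y$ is $O(B^N/y+B^{N-1})$, by the geometric sieve \cite[Thm.~3.3]{Bha}. Otherwise some $\psi_i(x)$ lies in one of $O(1)$ ideals $\fa$ above $p$ with $\Nm\fa\geq p^2$. Such an ideal has $O(B^{d_i}/\Nm\fa)$ non-zero elements of size $O(B)$, and each has $O(B^{N-d_i})$ preimages. Summing over $p>y$ gives $O(B^N/y)$. Since $\Delta\leq r$, this is negligible.
\end{proof}

To evaluate $S_w$, approximate $\Omega$ by finitely many cubes on which $\mathcal N\neq0$, chosen independently of $w$. For each $w$ approximate $\prod_{p\leq w}E_p$ by admissible classes. This is possible because the local characters are locally constant where $\mathcal N\neq0$. Both approximations are justified by \eqref{eq:upper}. Theorem \ref{thm:corr} now gives, for $B$ large in terms of $w$,
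\[
S_w=B^N\prod_i\fm_i\cdot\Big(\sum_{\chi\in X}\e^{-\tau|\chi|}\int_\Omega\chi_\infty\prod_{p\leq w}\int_{E_p}\chi_p+\frac{o_w(1)}{(\log w)^\Delta}\Big).
\]
Insert \eqref{eq:mean}, use Lemma \ref{lem:tail} and let $w\to\infty$. We find that
\begin{equation}\label{eq:laplace}
\lim_{B\to\infty}\frac{(\log B)^\Delta}{B^N}\sum_{x\in B\Omega}\Big(\frac\tau{\log\log B}\Big)^{\omega(x)}=\sum_{\chi\in X}c(\chi)\e^{\tau(\Delta-|\chi|)}
\end{equation}
for every $\tau\geq0$. The expressions on the left are polynomials in $\tau$ with non-negative coefficients, so they are locally uniformly bounded on the complex plane. By Vitali's theorem their coefficients converge to those of the right-hand side. This proves the asymptotic formula and \eqref{eq:cj}.

By orthogonality, $c_0$ is a positive multiple of the limit of $\prod_{p\leq w}(1-1/p)^{-\Delta}$ times the measure of \eqref{eq:positive}. Fix a large $w_0$. For $w>w_0$ this measure is at least its value at $w_0$ multiplied by $\prod_{w_0<p\leq w}\vol E_p^\circ$. The limit is therefore positive, by \eqref{eq:cheb}. \qed

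\section{Application to fibrations}\label{sec:fib}

\subsection{Set-up}

We treat Theorems \ref{thm:closed} and \ref{thm:cones} together, with $l$ as in Theorem \ref{thm:j}. Let $D_1,\dots,D_r$ be the bad divisors. We add general hyperplanes to the list, if necessary, so that $r\geq3$.

In Theorem \ref{thm:cones} we are given maps $\psi_i:k^{l+1}\to K_i$. In Theorem \ref{thm:closed} we identify $k^{l+1}$ with the space of binary forms of degree $m$. We put $K_i=k(D_i)$, write $D_i=(a_i:b_i)$ with $a_i,b_i\in K_i$, and define $\psi_i(g)=g(a_i,b_i)$. This map is surjective. Its kernel consists of the multiples of the irreducible form that defines $D_i$. As $m\geq\deg D_i$, the kernel is non-zero and its elements have no common zero other than $D_i$. Hence \eqref{eq:kernels} holds in both cases. After scaling we may assume that each $\psi_i$ has integral coefficients.

In both cases $\Sigma_{D_i}$ is the preimage of a conjugation-stable subset $\mathcal C_i$ of a finite Galois group $\Gal(K_i'/K_i)$. This subset contains the identity, because there is a component of multiplicity $1$. We obtain data with $\delta_i=\delta_{D_i}$ and $\Delta=\Delta(\pi)$.

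Put $\mathcal N_k=\prod_i\Nm_{K_i/k}\psi_i$. Choose a non-zero form $\Theta$, divisible by $\mathcal N_k$, such that every $x$ with $\Theta(x)\neq0$ defines a point of $U$, respectively a reduced divisor supported in $U$. We call such an $x\in k_v^{l+1}$ \emph{soluble} if that point, respectively each point of that divisor, lifts to $V$ over its residue field. Since $\pi$ is smooth and proper above $U$, solubility is a locally constant condition where $\Theta\neq0$. For binary forms one also uses Krasner's lemma here.

\subsection{Local solubility}

\begin{lemma}\label{lem:local}
There is a closed subset $Z_0\subset\mathbb A^{l+1}_k$ of codimension at least $2$, containing the origin, with the following property for almost all primes $\fp$ of $k$. Let $x\in\OO_\fp^{l+1}$ satisfy $\Theta(x)\neq0$, $x\bmod\fp\notin Z_0$ and $v_\fp(\mathcal N_k(x))\leq1$. Then $x$ is insoluble if and only if some $\psi_i(x)$ is divisible by a bad prime of $K_i$ above $\fp$.
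\end{lemma}

\begin{proof}
Choose a model of $\pi$, and a reduced divisor $\mathcal D$ that contains the $D_i$ and the complement of $U$. We discard finitely many primes and a closed subset of $\PP^n$ of codimension $2$ that contains the singular locus of $\mathcal D$. The following three facts then hold.
\begin{enumerate}
\item The fibre above a closed point of the model outside $\mathcal D$ is split. The fibre above a closed point of a component $D$ of $\mathcal D$ is split if and only if the Frobenius class of the point lies in $\Sigma_D$. This follows by spreading out the components of the generic fibre over $D$.
\item If a local point reduces to a point with split fibre, then its own fibre has a local point. This follows from the Lang--Weil estimate and Hensel's lemma, and holds over every finite extension of $k_\fp$.
\item If an $\OO_\fp$-point meets $\mathcal D$ transversally at a point with non-split fibre, then its own fibre has no $k_\fp$-point. This is \cite[Thm.~2.8]{LS16}.
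\end{enumerate}
By (1), non-split fibres occur only above the $D_i$. So $x$ is soluble if $\mathcal N_k(x)$ is a unit. Otherwise there is exactly one index $i$ and one prime $\mathfrak P\mid\fp$ of $K_i$ dividing $\psi_i(x)$. This prime has degree one over $\fp$ and divides $\psi_i(x)$ exactly once.

In the case of Theorem \ref{thm:cones}, let $Z_0$ be the cone over the discarded set, together with the origin. Then $x$ meets $\mathcal D$ transversally at a point of $D_i$ whose Frobenius class maps to that of $\mathfrak P$. The three facts give the result.

In the case of Theorem \ref{thm:closed}, let $Z_0$ be the set of forms that vanish to order at least $2$ at a geometric point of some $D_i$. The prime $\mathfrak P$ defines an $\OO_\fp$-point of $D_i$, whose reduction is a simple root of $x$ modulo $\fp$. By Hensel's lemma this root lifts to an $\OO_\fp$-rational root of $x$. The lift meets $D_i$ transversally, because $v_{\mathfrak P}(\psi_i(x))=1$. Its fibre therefore has no $k_\fp$-point precisely when $\mathfrak P$ is bad. Every other root of $x$ reduces to a point outside all the $D_j$, and so its fibre is soluble by (2).
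\end{proof}

\subsection{Proof of the asymptotic formulae}

We use Schanuel's parametrisation \cite{Sch}. Let $\fc$ run over integral representatives of the ideal classes of $k$. There is a region $\Omega_0\subset(k\otimes\RR)^{l+1}$ with the following property. Each point of $\PP^l(k)$ of height at most $B$ is represented, for exactly one $\fc$, by a vector
\[
x\in\fc^{l+1}\cap(B\Nm\fc)^{1/[k:\QQ]}\Omega_0
\]
whose coordinates generate $\fc$. This vector is unique up to roots of unity.

Fix $\fc$ and identify $\fc^{l+1}$ with $\ZZ^N$, where $N=(l+1)[k:\QQ]$. For $x\in\ZZ_p^N$ put $\theta_p(x)=\infty$ if the coordinates of $x$ do not generate $\fc\otimes\ZZ_p$. Otherwise let $\theta_p(x)$ be the number of $\fp\mid p$ at which $x$ is insoluble. On the null set where $\Nm_{k/\QQ}\Theta$ vanishes, we define $\theta_p$ by the formula in \eqref{eq:hyp} instead. The boundary of $E_p$ lies in this null set.

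Choose two coprime polynomials over $k$ that vanish on $Z_0$, and let $Z$ be the common zero locus of their norms to $\QQ$. The norms are again coprime, so $Z$ has codimension at least $2$. Lemma \ref{lem:local} shows that \eqref{eq:hyp} holds.

The zeros of $\Theta$, and the reducible forms when $m\geq2$, form a thin subset of $\PP^l(k)$. They number $O(B^{l+1-\gamma})$ for some $\gamma>0$ \cite[Ch.~13]{Ser97}, and can be ignored. For all other points $\omega=\omega_\pi$. Theorem \ref{thm:abstract} with $\Omega=\Omega_0$, summed over $\fc$, therefore proves Theorem \ref{thm:j}. Now take $j=0$, and let $\Omega$ be the set of vectors in $\Omega_0$ that are soluble at every archimedean place. This gives the asymptotic formulae in Theorems \ref{thm:closed} and \ref{thm:cones}. \qed

\subsection{Positivity of the constant}\label{sec:positive}

Suppose that $(M_v)\in V(\Adele_k)^{\mathrm{vert}}$. We verify that \eqref{eq:positive} has positive measure for some $\fc$. For a place $v$ of $k$ define $\chi_v(x)$ as in \S\ref{sec:count}, using the places of the $K_i$ above $v$. Let $\chi^k$ be the product of the restrictions of the $\chi_i$ to the id\`eles of $k$. Then
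\begin{equation}\label{eq:scale}
\chi_v(\lambda x)=\chi^k_v(\lambda)\chi_v(x)\qquad(\lambda\in k_v^\times).
\end{equation}
Let $X^0$ be the group of $\chi\in X$ with $\chi^k=1$.

We first consider Theorem \ref{thm:cones}. For $\chi\in X^0$ put
\[
b_\chi=\sum_i\cores_{K_i/k}\big(\chi_i,\psi_i(x)/x_0\big)\in\Br k(\PP^n).
\]
These classes form a finite subgroup of $\Br U'$, where $U'$ is the locus $x_0\Theta\neq0$. By local class field theory and \eqref{eq:scale}, the local invariant of $b_\chi$ at $x\in U'(k_v)$, written multiplicatively, is $\chi_v(x)$. The point $(M_v)$ is orthogonal to those $\pi^*b_\chi$ that lie in $\Br V$.

Let $S$ be a large finite set of places. Harari's formal lemma \cite[Cor.~2.6.1]{Har} gives a finite set $S'\supset S$ and points $M'_v\in\pi^{-1}(U')(k_v)$ for $v\in S'$, arbitrarily close to $M_v$ for $v\in S$, such that the invariants of each $b_\chi$ at these points sum to zero. Choosing vectors $x_v$ that represent $\pi(M_v')$, we obtain soluble vectors with
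\begin{equation}\label{eq:formal}
\prod_{v\in S'}\chi_v(x_v)=1\qquad\text{for all }\chi\in X^0.
\end{equation}

For Theorem \ref{thm:closed}, run this argument on $\PP^1$, representing a point by a linear form $\ell$ that vanishes at it and using the maps $\ell\mapsto\ell(a_i,b_i)$. It yields linear forms $\ell_v$. Since $\psi_i(\ell_v^m)=\ell_v(a_i,b_i)^m$, the forms $\ell_v^m$ satisfy \eqref{eq:formal}. Let $x_v$ be a form close to $\ell_v^m$ with $\Theta(x_v)\neq0$. Then \eqref{eq:formal} still holds. Also $x_v$ is soluble, because its roots lie in a small disc on which $\pi$ has an analytic section defined over $k_v$.

The rest of the argument is the same in both cases. For $v\notin S'$ choose an integral vector $x_v$ whose reduction lies outside $Z_0$ and satisfies $\Theta\neq0$. It is soluble by Lemma \ref{lem:local}, and $\chi_v(x_v)=1$ for all $\chi\in X$. The map $\chi\mapsto\prod_v\chi_v(x_v)$ is a character of $X/X^0$. This group embeds, through $\chi\mapsto\chi^k$, in the group of id\`ele class characters of $k$. By duality and \eqref{eq:scale}, we can multiply $(x_v)$ by an id\`ele to arrange that
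\[
\prod_v\chi_v(x_v)=1\qquad\text{for all }\chi\in X.
\]
This relation, and solubility, are preserved under multiplication by $k^\times$, under multiplication of $x_\infty$ by a positive real number, and under small perturbations at finitely many places.

Multiplying by an element of $k^\times$, we may assume that the finite components generate one of the ideals $\fc$. The countably many translates of $\Omega_0$ by units and positive rational numbers cover almost all of $(k\otimes\RR)^{l+1}$. So we may also assume that a small neighbourhood of $x_\infty$ meets $\Omega_0$ in positive measure. Then \eqref{eq:positive} has positive measure for all large $w$, and $c>0$.

Conversely, if $c>0$ in Theorem \ref{thm:cones}, then some fibre above $U(k)$ is everywhere locally soluble, and so $V(\Adele_k)^{\mathrm{vert}}\neq\emptyset$. This completes the proofs of Theorems \ref{thm:closed} and \ref{thm:cones}. \qed

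\subsection{Proof of Corollary \ref{cor:BM}}

Let $(M_v)\in V(\Adele_k)^{\mathrm{vert}}$, and let $S$ and $M'_v$ be as in \S\ref{sec:positive}. We add to the counting problem the condition that $x$ lies in a small ball around $\pi(M'_v)$ in $\PP^n(k_v)$ for each $v\in S$. This changes only $\Omega$ and finitely many $\theta_p$. The condition is invariant under scaling, so \S\ref{sec:positive} still gives a positive constant. Hence every dense open subset of $U$ contains a rational point that lies in these balls and has an everywhere locally soluble fibre. By the implicit function theorem this fibre has $k_v$-points close to $M'_v$ for $v\in S$. The hypothesis on the fibres then provides a rational point close to them. \qed

\subsection{The leading constant over $\QQ$}

For $k=\QQ$ we may take $\Omega_0=[-1,1]^{l+1}$, and each point has two representatives. If $\chi\notin X^0$, then $\chi^\QQ$ is non-trivial on $\ZZ_p^\times$ for some $p$, and $c(\chi)=0$ by \eqref{eq:scale}. The constant in Theorems \ref{thm:closed} and \ref{thm:cones} is therefore
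\[
c=\frac12\prod_{D\text{ bad}}\frac{(\deg D)^{\delta_D-1}}{\Gamma(\delta_D)}\sum_{\chi\in X^0}\int_\Omega\chi_\infty(x)\,\mathrm dx\ \prod_p\Big(1-\frac1p\Big)^{-\Delta(\pi)}\int_{E_p}\chi_p(x)\,\mathrm dx.
\]
Here $\Omega$ is the set of soluble vectors in $\Omega_0$, and $E_p$ is the set of soluble primitive vectors in $\ZZ_p^{l+1}$. This has the shape predicted in \cite{LRS}, with the classes $b_\chi$ in the role of the subordinate Brauer group.

\begin{thebibliography}{MSSW}

\bibitem[AW]{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

\bibitem[Bha]{Bha} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem[BSZ]{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, \emph{Disjointness of Moebius from horocycle flows}, Dev. Math. \textbf{28}, Springer, 2013, 67--83.

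\bibitem[BMS]{BMS} T. Browning, L. Matthiesen and A. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. \textbf{180} (2014), 381--402.

\bibitem[CKR]{CKR} S. Chan, P. Koymans and N. Rome, \emph{Serre's problem for multiple conics}, arXiv:2504.21792.

\bibitem[CFZ]{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. \textbf{25} (2015), 733--762.

\bibitem[DLS]{DLS} K. Destagnol, J. Lyczak and E. Sofos, \emph{Local solubility in generalised Ch\^atelet varieties}, arXiv:2504.11388.

\bibitem[FH]{FH} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. \textbf{30} (2017), 67--157.

\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc., 2010.

\bibitem[GS]{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

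\bibitem[GT10]{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem[GT12a]{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540; erratum, arXiv:1311.6170.

\bibitem[GT12b]{GTmob} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

\bibitem[GTZ]{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012), 1231--1372.

\bibitem[Har]{Har} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. \textbf{75} (1994), 221--260.

\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. \textbf{183} (2016), 229--295.

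\bibitem[Kai]{Kai} W. Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.

\bibitem[K\'at]{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem[Lou]{Lou18} D. Loughran, \emph{The number of varieties in a family which contain a rational point}, J. Eur. Math. Soc. \textbf{20} (2018), 2539--2588.

\bibitem[LM]{LM} D. Loughran and L. Matthiesen, \emph{Frobenian multiplicative functions and rational points in fibrations}, arXiv:1904.12845.

\bibitem[LRS]{LRS} D. Loughran, N. Rome and E. Sofos, \emph{The leading constant for rational points in families}, arXiv:2210.13559.

\bibitem[LSm]{LS16} D. Loughran and A. Smeets, \emph{Fibrations with few rational points}, Geom. Funct. Anal. \textbf{26} (2016), 1449--1482.

\bibitem[LSo]{LSo} D. Loughran and E. Sofos, \emph{An Erd\H{o}s--Kac law for local solubility in families of varieties}, Selecta Math. \textbf{27} (2021).

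\bibitem[Mat]{Mat} L. Matthiesen, \emph{On the square-free representation function of a norm form and nilsequences}, arXiv:1409.5028.

\bibitem[MSSW]{MSSW} V. Mitankin, L. Sch\"afer, D. Schindler and F. Wilsch, \emph{On everywhere locally soluble varieties in families over toric bases}, arXiv:2609.01825.

\bibitem[PS]{PS} S. W. Park and E. Sofos, \emph{On the application of large deviation estimates to local solubility in families of varieties}, arXiv:2507.08173.

\bibitem[Sal]{Sal88} P. Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988), 505--524.

\bibitem[Sch]{Sch} S. Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France \textbf{107} (1979), 433--449.

\bibitem[Ser90]{Ser90} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\mathrm{Br}_2(\QQ(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris \textbf{311} (1990), 397--402.

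\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[Sof]{Sof16} E. Sofos, \emph{Serre's problem on the density of isotropic fibres in conic bundles}, Proc. Lond. Math. Soc. \textbf{113} (2016), 261--288.

\bibitem[Sun]{Sun} W. Sun, \emph{Sarnak's conjecture for nilsequences on arbitrary number fields and applications}, arXiv:1902.09712.

\bibitem[TZ]{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), Paper No. 13.

\bibitem[Ten]{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Amer. Math. Soc., 2015.

\end{thebibliography}
\end{document}
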